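\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref,fullpage,enumitem}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\H}{\mathbb{H}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\MCP}{\mathsf{MCP}}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\intr}{int}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Rectifiability of collapsed spaces with the measure contraction property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $\MCP(K,N)$ space with $N \leq 3$ is rectifiable, with no assumption on densities, tangents or branching. This follows from a criterion valid for all $N$: a $k$-dimensional Cheeger chart is rectifiable if and only if the measure is pointwise doubling with exponent $k+1$ on it, and one-dimensional charts are always rectifiable.
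\end{abstract}

\maketitle

\section{Introduction}

The curvature-dimension condition $\CD(K,N)$ of Lott-Villani \cite{LV} and Sturm \cite{sturm} expresses a lower Ricci curvature bound on a metric measure space. It implies Ohta's measure contraction property $\MCP(K,N)$ \cite{ohta,rajala}, which is the condition studied here. A basic question is when these conditions force rectifiability. The stronger $\RCD(K,N)$ condition always does, by Mondino-Naber \cite{MN}. For $\CD(K,N)$ the question is one of the main open problems of the theory, see \cite{MR}. For $\MCP(K,N)$ the answer can be negative, since the Heisenberg group $\H$ satisfies $\MCP(0,5)$ \cite{juillet}.

Outside the $\RCD$ class, the known rectifiability theorems assume bounds on the densities
$$\Theta^n_*(x) = \liminf_{r \to 0} \frac{\m(B(x,r))}{r^n}, \qquad \Theta^{n*}(x) = \limsup_{r \to 0} \frac{\m(B(x,r))}{r^n}.$$
Magnabosco-Mondino-Rossi \cite{MMR} and Magnabosco-Rossi \cite{MR} treat $\CD$ spaces that have positive finite $n$-densities and unique tangents. For $\MCP(K,N)$, the result of \cite{MMR} also needs $n = N$, that is, the space must be non-collapsed. Li \cite{li} removed the uniqueness of tangents in this non-collapsed case. We show that in low dimensions none of these hypotheses is needed.

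\begin{theorem}\label{t:low}
Every $\MCP(K,N)$ space with $1 < N \leq 3$ is rectifiable. Moreover, let $N \in (1,\infty)$ be arbitrary and suppose that a $\MCP(K,N)$ space satisfies $0 < \Theta^n_* \leq \Theta^{n*} < \infty$ almost everywhere for some $n \leq 3$. Then $n \in \N$ and the space is $n$-rectifiable.
\end{theorem}

In particular, all $\CD(K,3)$ spaces are rectifiable. The dimension may vary from one part of the space to another, as it does in the examples of Ketterer-Rajala \cite{KR}.

Theorem \ref{t:low} comes from a statement about Cheeger charts that holds in every dimension. We say that $(D_q)$ holds at $x$ if there are $b,R > 0$ such that
\begin{align}
\m(B(x,s)) \geq b \left(\frac{s}{r}\right)^q \m(B(x,r)), \qquad \forall\, 0 < s \leq r \leq R. \label{eq:D}
\end{align}
Bishop-Gromov gives $(D_N)$ everywhere, and positive finite $n$-densities give $(D_n)$.

\begin{theorem}\label{t:main}
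Let $N \in (1,\infty)$ and let $(U,\phi)$ be a $k$-dimensional chart of a $\MCP(K,N)$ space.
\begin{enumerate}[label=(\alph*)]
\item If $k = 1$, then $U$ is $1$-rectifiable.
\item For every $k$, the set $U$ is $k$-rectifiable if and only if $(D_{k+1})$ holds at almost every point of $U$.
\end{enumerate}
In particular, a chart that is not rectifiable has dimension $2 \leq k < N-1$.
\end{theorem}

Both parts fail if one only assumes doubling and a Poincar\'e inequality, as the Laakso spaces \cite{laakso} show. The group $\H$ has $k = 2$ and satisfies $(D_4)$, so $k+1$ cannot be replaced by $k+2$. We do not settle the general problem for $\CD(K,N)$, and we do not know whether unrectifiable $\MCP(K,N)$ spaces exist for $3 < N < 5$. For $N > 3$, our results neither contain nor follow from the theorem of \cite{li}.

As in \cite{li}, we must rule out pairs of nearby points on which $\phi$ almost agrees. The argument there uses that geodesics fill up small balls, which relies on non-collapsing. We study instead the fibers of a blow-up $\pi : Y \to \R^k$ of $\phi$. Consider the isometric lifts to $Y$ of lines pointing in an exposed direction of the unit ball. We show that these lifts are unique at almost every point, and that at \emph{every} point their endpoints form a connected set. It follows that the fibers of $\pi$ are linearly connected (Proposition \ref{p:fibers}). If some fiber is not a point, then $\phi$ and a distance function together nearly cover a box in $\R^{k+1}$. Under $(D_{k+1})$, this contradicts the differentiability of the distance function. Nothing is assumed about the tangent norms.

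Several ideas are borrowed. Contracting toward finitely many points and comparing measures is the standard route to optimal maps in non-branching spaces \cite{CH,CM,kell}. The choice of the point $p_0$ in Lemma \ref{l:connected} is Ekeland's argument \cite{ekeland}. Passing from tangents to the space by a multiscale construction that stops on the complement of a good set follows Bate \cite{bate}. For earlier results on one-dimensional spaces, see Schultz \cite{schultz}.

\subsection{Preliminaries}

Throughout, $(X,d,\m)$ is a complete separable length space with more than one point, and $\m$ is a locally finite Borel measure with full support. Geodesics have constant speed. We write $\gamma_t = e_t(\gamma) = \gamma(t)$.

We use $\MCP(K,N)$ through the following direct consequence of its definition \cite{ohta}. There is a function $\lambda$, with $\lambda(\rho) \to 1$ as $\rho \to 0$, such that for small $\rho$, every $x \in X$ and every Borel set $G \subset B(x,\rho)$, some measure $\Pi$ on the geodesics $\gamma : [0,1] \to X$ starting at $x$ satisfies
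\begin{align}
(e_1)_*\Pi = \m|_G, \qquad (e_t)_*\Pi \leq \lambda(\rho)\, t^{-N} \m \quad \text{for } 0 < t \leq 1. \label{eq:MCP}
\end{align}
By Bishop-Gromov \cite[Theorem 5.1]{ohta}, $X$ is locally uniformly doubling, proper and geodesic.

A Borel set $U$ is {\em $k$-rectifiable} if $\m|_U \ll \cH^k$ and $\m$-almost all of $U$ is covered by countably many Lipschitz images of subsets of $\R^k$. The space $X$ is {\em rectifiable} if almost all of it is covered by countably many such sets, with $k$ allowed to vary.

A {\em $k$-dimensional chart} is a Borel set $U$ of positive measure together with a Lipschitz map $\phi : X \to \R^k$ with the following property. For every Lipschitz $f : X \to \R$ and a.e.\ $x \in U$, there is a unique linear map $Df(x) : \R^k \to \R$ with
$$f(y) = f(x) + Df(x)(\phi(y) - \phi(x)) + o(d(x,y)).$$
We scale $\phi$ to be $1$-Lipschitz for the Euclidean norm $|\cdot|$. A $\MCP(K,N)$ space satisfies a local Poincar\'e inequality for some exponent by Eriksson-Bique \cite{EB}. So by Cheeger \cite{cheeger}, it is covered up to a null set by countably many charts, of dimensions $k \geq 1$. By De Philippis-Marchese-Rindler \cite{DMR}, every chart satisfies $\phi_*(\m|_U) \ll \cL^k$.

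Let $\Lip f(x)$ be the upper pointwise Lipschitz constant. For a.e.\ $x \in U$, the formula $\|a\|_x^* = \Lip(a \circ \phi)(x)$ defines a norm on $(\R^k)^*$, and $\Lip f(x) = \|Df(x)\|_x^*$ wherever $f$ is differentiable. Let $\|\cdot\|_x$ be the dual norm on $\R^k$.

Given $x_0 \in U$ and $r_i \to 0$, let $X_i$ be $X$ with the metric $d_i = d/r_i$ and the measure $\m_i = \m/\m(B(x_0,r_i))$, and let $\phi_i = (\phi - \phi(x_0))/r_i$. After passing to a subsequence, the pointed spaces $X_i$ converge inside a common proper metric space $W$ to a proper geodesic space $(Y,d,\nu)$, and $\phi_i$ converges to a map $\pi : Y \to \R^k$. The measure $\nu$ is doubling and has full support. We call $(Y,\pi)$ a {\em blow-up} at $x_0$.

The blow-up theorem of Cheeger-Kleiner-Schioppa \cite[Section 1]{CKS} says that for a.e.\ $x_0 \in U$, every blow-up $\pi$ is a {\em metric submersion} onto $(\R^k,\|\cdot\|_{x_0})$. This means that $\pi$ is $1$-Lipschitz, and that for all $y \in Y$ and $w \in \R^k$ there is $y' \in \pi^{-1}(w)$ with $d(y,y') = \|\pi(y) - w\|_{x_0}$. We call $x_0$ {\em generic} if this holds, $x_0$ is a density point of $U$, and $x \mapsto \|\cdot\|_x^*$ is approximately continuous at $x_0$. Almost every point of $U$ is generic.

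\subsection{AI use disclosure}
The arguments and the text of this paper were produced by Claude, an AI model. They have not been independently refereed.

\section{Lines in blow-ups}

In this section we fix a blow-up $(Y,\pi)$ at a generic point $x_0$ and write $\|\cdot\| = \|\cdot\|_{x_0}$. We also fix an exposed point $v$ of the unit ball. Thus there is a functional $a$ of dual norm $1$ such that $v$ is the only point of the unit ball with $a(v) = 1$. Put $h = a \circ \pi$ and $h_i = a \circ \phi_i$. Everything below also applies to $-v$ and $-a$.

For $t \in \R$ and $y \in Y$, let
$$T_t(y) = \{y' \in Y : \pi(y') = \pi(y) + tv, \ d(y,y') = |t|\},$$
and let $T_tA = \bigcup_{y \in A} T_t(y)$. The sets $T_t(y)$ are nonempty and compact. The map $(t,y) \mapsto T_t(y)$ has closed graph, and so it is upper semicontinuous. For $t > 0$, define
$$E_t(x,y) = \frac{d(x,y)^2}{2t} + \frac{t}{2} - h(y) + h(x) = \frac{(d(x,y) - t)^2}{2t} + \big(d(x,y) - h(y) + h(x)\big).$$
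Then $E_t \geq 0$. Since $v$ is exposed by $a$, we have $E_t(x,y) = 0$ exactly when $y \in T_t(x)$. Also
\begin{align}
E_{s+t}(x,y) \leq E_s(x,z) + E_t(z,y), \label{eq:sub}
\end{align}
with equality if $z = \gamma_s$ for a geodesic $\gamma : [0,s+t] \to Y$ from $x$ to $y$. Hence $T_{s+t} = T_s \circ T_t$ for $s,t \geq 0$.

Let $A \subset Y$ be compact. A geodesic $\gamma : [0,t] \to Y$ is an {\em $A$-geodesic} if $\gamma_0$ minimizes $E_t(\cdot,\gamma_t)$ over $A$. By \eqref{eq:sub}, its restriction to $[0,s]$ is again an $A$-geodesic. In particular, $\gamma_s \in T_sA$ if and only if $E_s(\gamma_0,\gamma_s) = 0$.

We will differentiate in the direction $v$ before passing to the limit. As $x_0$ is generic, we can choose $\epsilon_i \to 0$ and Borel sets $U_i \subset U$ with two properties. First, $\|\cdot\|_x^*$ is within a factor $1 + \epsilon_i$ of $\|\cdot\|_{x_0}^*$ for $x \in U_i$. Second, $\m_i(B \cap X_i \setminus U_i) \to 0$ for every bounded $B \subset W$. For a Lipschitz function $f_i$ on $X_i$, put
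$$\partial f_i = Df_i(v)\, \mathbf{1}_{U_i},$$
where the differential is taken with respect to $\phi_i$.

A {\em test sequence} consists of $L$-Lipschitz functions $f_i : X_i \to [0,1]$, for some $L$, that are supported in a fixed bounded set and converge to a function $f$ on $Y$. After passing to a subsequence, $\partial f_i \, \m_i \rightharpoonup g \nu$ for some $g$ with $|g| \leq L$. We fix such a subsequence for each test sequence.

\begin{lemma}\label{l:plan}
Let $A,G \subset Y$ be compact and $t > 0$. There is a measure $\Pi$ on the $A$-geodesics $\gamma : [0,t] \to Y$ with
$$(e_t)_*\Pi = \nu|_G, \qquad (e_s)_*\Pi \leq (t/s)^N \nu \quad \text{for } 0 < s \leq t.$$
If $G \subset T_tA$ and a test sequence is given, then $\Pi$ can be chosen so that
\begin{align}
\int \big(f(\gamma_t) - f(\gamma_{t-\delta})\big) \, d\Pi = \delta \int_G g \, d\nu + o(\delta) \qquad \text{as } \delta \downarrow 0. \label{eq:first}
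\end{align}
\end{lemma}

\begin{proof}
Choose finite ordered sets $A_i \subset X_i$ converging to $A$ in the Hausdorff sense. Let $G_i$ be the intersection of $X_i$ with a neighborhood of $G$ in $W$, which shrinks to $G$ so slowly that $\m_i|_{G_i} \rightharpoonup \nu|_G$.

For $s > 0$ and $z \in X_i$, let $x(s,z)$ be the first point of $A_i$ that minimizes $h_i + d_i(\cdot,z)^2/2s$. Suppose $\gamma : [0,t] \to X_i$ is a geodesic from $x(t,y)$ to $y$. By the inequality \eqref{eq:sub} in $X_i$, the point $\gamma_0$ is a minimizer for $(s,\gamma_s)$, and every minimizer for $(s,\gamma_s)$ is one for $(t,y)$. Hence $x(s,\gamma_s) = x(t,y)$.

Partition $G_i$ according to the value of $x(t,\cdot)$, and apply \eqref{eq:MCP} to each piece with that value as the starting point. By the previous paragraph, the resulting measures are carried by disjoint sets at each time $s > 0$. So their sum $\Pi_i$ satisfies
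$$(e_s)_*\Pi_i = \rho_{i,s}\m_i, \qquad \rho_{i,s} \leq (1 + o(1))(t/s)^N.$$
Any subsequential weak limit $\Pi$ of the $\Pi_i$ has the first two properties.

Now suppose $G \subset T_tA$ and fix $0 < \delta \leq t/2$. Every limit of geodesics used by the $\Pi_i$ satisfies $E_t(\gamma_0,\gamma_t) = 0$. By compactness, the speeds of these geodesics tend to $1$ and $h_i(\gamma_t) - h_i(\gamma_{t-\delta}) \to \delta$, uniformly.

Consider the bounded vectors $w = (\phi_i \circ \gamma)'(s)$ under the measure $\Pi_i \otimes ds$, for $s \in [t-\delta,t]$. The densities $\rho_{i,s}$ are bounded. So outside a set of measure $o(1)$, we have $\gamma_s \in U_i$ and $f_i$ is differentiable at $\gamma_s$. For a.e.\ such pair $(\gamma,s)$,
$$\|w\| \leq 1 + o(1), \qquad (f_i \circ \gamma)'(s) = Df_i(\gamma_s)(w).$$
The mean of $a(w)$ tends to $1$ and $v$ is exposed, so $w \to v$ in measure. Therefore the left side of \eqref{eq:first} equals
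$$\lim_i \int_{t-\delta}^t \int \rho_{i,s} \, \partial f_i \, d\m_i \, ds.$$

Let $\chi : W \to [0,1]$ be continuous, equal to $1$ on the $2\delta$-neighborhood of $G$ and equal to $0$ off its $3\delta$-neighborhood. Put $\kappa = (1 - \delta/t)^{-N}$ and $\omega(\delta) = \kappa \int \chi \, d\nu - \nu(G)$. As $G$ is compact, $\omega(\delta) \to 0$ when $\delta \to 0$. We have $\rho_{i,s} \leq (\kappa + o(1))\chi$, and the total mass of $\rho_{i,s}\m_i$ tends to $\nu(G)$. So, uniformly in $s$,
$$\|\kappa\chi - \rho_{i,s}\|_{L^1(\m_i)} \leq \omega(\delta) + o(1), \qquad \|\kappa\chi - \mathbf{1}_G\|_{L^1(\nu)} = \omega(\delta).$$
Since $\int \chi \, \partial f_i \, d\m_i \to \int \chi g \, d\nu$, the error in \eqref{eq:first} is at most $2L\delta\,\omega(\delta)$.
\end{proof}

\begin{lemma}\label{l:ode}
Let $A \subset Y$ be compact. Then $\nu(T_tA) \geq \nu(A)$ for all $t$. For every test sequence, $\int g \, d\nu \leq 0$. Moreover, $F_A(t) = \int_{T_tA} f \, d\nu$ is locally Lipschitz on $(0,\infty)$ and
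\begin{align}
0 \leq F_A'(t) - \int_{T_tA} g \, d\nu \leq \frac{N}{t} F_A(t) \qquad \text{for a.e. } t > 0. \label{eq:ode}
\end{align}
\end{lemma}

\begin{proof}
Let $G$ be compact. Apply Lemma \ref{l:plan} to the direction $-v$, with time $\tau$, source set $T_\tau G$ and target $G$. This replaces $g$ by $-g$. The geodesics have unit speed, and at time $\tau - \delta$ they lie in $T_\delta G$ with density at most $(1 - \delta/\tau)^{-N}$. As $\tau$ is arbitrarily large, we get
\begin{align}
\nu(T_\delta G) \geq \nu(G), \qquad \int_{T_\delta G} f \, d\nu \geq \int_G f \, d\nu - L\delta\,\nu(G) \label{eq:crude}
\end{align}
for all $\delta > 0$. From \eqref{eq:first} we also get
\begin{align}
\liminf_{\delta \downarrow 0} \frac{1}{\delta} \left( \int_{T_\delta G} f \, d\nu - \int_G f \, d\nu \right) \geq \int_G g \, d\nu. \label{eq:forward}
\end{align}
The first inequality in \eqref{eq:crude}, for $v$ and for $-v$, is the first claim. Taking for $G$ a large ball in \eqref{eq:forward} gives $\int g \, d\nu \leq 0$.

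Next apply Lemma \ref{l:plan} to the direction $v$, with source set $A$ and target $T_tA$. At time $s < t$ the geodesics lie in $T_sA$, so
$$F_A(t) \leq (t/s)^N F_A(s) + L(t-s)\nu(T_tA).$$
Together with \eqref{eq:crude} for $G = T_sA$, this shows that $F_A$ is locally Lipschitz. By \eqref{eq:first}, we also have
$$F_A(t) \leq (1 - \delta/t)^{-N} F_A(t - \delta) + \delta \int_{T_tA} g \, d\nu + o(\delta).$$
This gives the upper bound in \eqref{eq:ode}. The lower bound is \eqref{eq:forward} with $G = T_tA$.
\end{proof}

The two bounds in \eqref{eq:ode} involve the same function $g$. This lets us use inclusion-exclusion in place of a non-branching assumption.

\begin{lemma}\label{l:unique}
Let $t \in \R$. If $A_1,A_2 \subset Y$ are disjoint and compact, then $\nu(T_tA_1 \cap T_tA_2) = 0$. Consequently, $T_t(y)$ is a single point for a.e.\ $y$, and $\nu(T_tA) = \nu(A)$ for every compact $A$.
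\end{lemma}

\begin{proof}
By symmetry, we may take $t > 0$ in the first claim. Let $I_t = T_tA_1 \cap T_tA_2$. For every test sequence,
$$\int_{I_t} f \, d\nu = F_{A_1}(t) + F_{A_2}(t) - F_{A_1 \cup A_2}(t).$$
Choosing $f = 1$ on a large ball shows that $\nu(I_t)$ is locally Lipschitz on $(0,\infty)$. The upper bound in \eqref{eq:ode} for $A_1$ and $A_2$ and the lower bound for $A_1 \cup A_2$ give
\begin{align}
\frac{d}{ds} \int_{I_s} f \, d\nu \leq \int_{I_s} g \, d\nu + \frac{2N}{s} \int f \, d\nu \qquad \text{for a.e. } s. \label{eq:incl}
\end{align}

Fix a time $t$ at which $\nu(I_t)$ is differentiable. Let $f_i$ be the restrictions to $X_i$ of one Lipschitz function on $W$ that equals $1$ on the open $\eta$-neighborhood of $I_t$ and $0$ off its $2\eta$-neighborhood. (If $I_t$ is empty, these neighborhoods are empty.) Then $g = 0$ a.e.\ on the $\eta$-neighborhood, and this neighborhood contains $I_s$ for all $s$ near $t$. Integrating \eqref{eq:incl} near $t$ and then letting $\eta \to 0$, we get
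$$\frac{d}{dt} \nu(I_t) \leq \frac{2N}{t} \nu(I_t).$$
But $I_t$ is empty for $t < \dist(A_1,A_2)/2$. By Gronwall's inequality, $\nu(I_t) = 0$ for all $t > 0$.

If $T_t(y)$ contains two points, then $y \in T_{-t}A_1 \cap T_{-t}A_2$ for two disjoint closed balls from a fixed countable family. This proves the second claim. Finally, let $A' \subset T_tA$ be a compact set on which $T_{-t}$ is single valued. Then $T_{-t}A' \subset A$, so $\nu(A') \leq \nu(A)$ by Lemma \ref{l:ode}. Taking the supremum over $A'$ gives $\nu(T_tA) \leq \nu(A)$, and the reverse inequality is in Lemma \ref{l:ode}.
\end{proof}

For topological arguments we need information at every point.

\begin{lemma}\label{l:connected}
The set $T_t(y)$ is connected for all $t \in \R$ and all $y \in Y$.
\end{lemma}

\begin{proof}
By symmetry, it suffices to treat $T_{-t}(y)$ with $t > 0$. Suppose this set splits into two nonempty disjoint compact pieces, and let $A_1,A_2$ be disjoint compact neighborhoods of them. In $[0,t] \times Y$, consider
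$$O = \{(s,z) : T_{-s}(z) \subset \intr A_1 \cup \intr A_2\}, \qquad Z = \{(s,z) : z \in T_sA_1 \cap T_sA_2\}.$$
The set $O$ is relatively open, $Z$ is compact, and both contain $p_* = (t,y)$.

We first find a point of $Z \cap O$ that is nearly the earliest one. Define
$$D\big((s,z),(s',z')\big) = d(z,z') - h(z') + h(z) + |h(z') - h(z) - (s' - s)|.$$
This function is continuous and nonnegative, and it satisfies the triangle inequality. It vanishes exactly when $s' \geq s$ and $z' \in T_{s'-s}(z)$. In particular, $D(p,p') = 0$ and $p' \in O$ imply $p \in O$.

Let $p_0 = (s_0,z_0)$ minimize $s + M D(p,p_*)$ over $p = (s,z) \in Z$. Then $D(p_0,p_*) \leq t/M$. By compactness, we can fix $M$ so large that $p_0 \in O$. We have $s_0 > 0$ because $A_1$ and $A_2$ are disjoint. Minimality and the triangle inequality give
\begin{align}
s \geq s_0 - M D(p,p_0), \qquad \forall\, p = (s,z) \in Z. \label{eq:ekeland}
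\end{align}

For small $\delta > 0$, put
$$B = \overline{B}(z_0,\delta), \qquad \tau = 9M\delta, \qquad S_j = T_{s_0-\tau}A_j \cap \overline{B}(z_0,\tau + \delta).$$
We claim that every $A_j$-geodesic $\gamma : [0,s_0] \to Y$ ending in $B$ satisfies $\gamma_{s_0-\tau} \in S_j$.

Since $z_0 \in T_{s_0}A_j$, such a geodesic has $E_{s_0}(\gamma_0,\gamma_{s_0}) \leq 3\delta$. As $\delta \to 0$, these geodesics subconverge to geodesics that end at $z_0$ and have $E_{s_0} = 0$. The graphs of the limits lie in $O$. So for small $\delta$, the graph of $\gamma$ lies in $O$, and in particular $\gamma_0 \in \intr A_j$. For small $s > 0$, we then have $T_{-s}(\gamma_s) \subset A_j$, and so $E_s(\gamma_0,\gamma_s) = 0$. Thus $\gamma$ has unit speed.

The times $s$ with $\gamma_s \in T_sA_j$ form an interval $[0,\sigma]$. Suppose $\sigma < s_0$. For $s > \sigma$, the set $T_{-s}(\gamma_s)$ misses $A_j$, so it lies in the other set $A_{3-j}$. Letting $s \downarrow \sigma$ gives $(\sigma,\gamma_\sigma) \in Z$. As $\gamma$ has unit speed,
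$$D\big((\sigma,\gamma_\sigma),p_0\big) \leq 2E_{s_0-\sigma}(\gamma_\sigma,\gamma_{s_0}) + D\big((s_0,\gamma_{s_0}),p_0\big) \leq 6\delta + 3\delta.$$
By \eqref{eq:ekeland}, $\sigma \geq s_0 - \tau$. This bound is trivial when $\sigma = s_0$, so the claim follows.

By Lemma \ref{l:unique}, we can choose $j$ with $\nu(B \setminus T_{s_0}A_j) \geq \nu(B)/2$. Let $G = B \cup T_\tau S_j$. Since $T_\tau S_j \subset T_{s_0}A_j$,
$$\nu(G) \geq \nu(S_j) + \tfrac{1}{2}\nu(B).$$
An $A_j$-geodesic on $[0,s_0]$ that ends at $z \in T_\tau S_j$ lies in $T_{-\tau}(z)$ at time $s_0 - \tau$. For a.e.\ such $z$ this set is a single point, which then belongs to $S_j$. Together with the claim, this shows that the measure given by Lemma \ref{l:plan} for $A_j$ and $G$ is carried by $S_j$ at time $s_0 - \tau$. Hence $\nu(G) \leq (1 - \tau/s_0)^{-N}\nu(S_j)$. By doubling,
$$\tfrac{1}{2}\nu(B) \leq \big((1 - \tau/s_0)^{-N} - 1\big)\nu(S_j) \leq C\delta\,\nu(B),$$
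with $C$ independent of $\delta$. This is a contradiction for small $\delta$.
\end{proof}

\begin{proposition}\label{p:fibers}
There is an integer $\Lambda \geq 1$, depending only on $\|\cdot\|_{x_0}$, with the following property. For each $w \in \R^k$ there is a set-valued map $P_w$ on $Y$ such that
$$\emptyset \neq P_w(y) \subset \pi^{-1}(w) \cap \overline{B}\big(y,\Lambda|\pi(y) - w|\big),$$
and $P_w$ sends compact connected sets to compact connected sets. In particular, any two points $y,y'$ of a fiber of $\pi$ lie in a compact connected subset of that fiber of diameter at most $3\Lambda\, d(y,y')$.
\end{proposition}

\begin{proof}
The unit ball is the closed convex hull of its exposed points. So there is a basis $v_1,\dots,v_k$ of exposed points. Let $\ell_1,\dots,\ell_k$ be the dual basis and let $T^j$ be the map $T$ for $v_j$. Define
$$P^j(y) = T^j_{\ell_j(w - \pi(y))}(y).$$
This map corrects the $j$-th coordinate of $\pi$ and does not change the others. It is upper semicontinuous and has compact connected values by Lemma \ref{l:connected}. So it sends compact connected sets to compact connected sets. The composition $P_w = P^k \circ \dots \circ P^1$ moves $y$ by at most $\sum_j |\ell_j(w - \pi(y))|$, which gives $\Lambda$. For the last statement, apply $P_w$ to a geodesic from $y$ to $y'$.
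\end{proof}

\section{Proof of the main theorems}

In both parts of Theorem \ref{t:main}, we will show that
\begin{align}
\liminf_{y \to x} \frac{|\phi(y) - \phi(x)|}{d(x,y)} > 0, \qquad \m\text{-a.e. } x \in U. \label{eq:goal}
\end{align}
This implies $k$-rectifiability. Indeed, \eqref{eq:goal} lets us cover almost all of $U$ by countably many Borel sets on which $\phi$ is biLipschitz. As $\phi_*(\m|_U) \ll \cL^k$, we also get $\m|_U \ll \cH^k$.

\subsection{One-dimensional charts}

Let $k = 1$. It suffices to show that $\pi$ is injective in every blow-up at a generic point, since a failure of \eqref{eq:goal} at $x_0$ produces a blow-up with two points in $\pi^{-1}(0)$. We keep the notation of Section 2. Suppose $h(y_1) = h(y_2)$ and $\ell = d(y_1,y_2) > 0$. Subtracting a constant from $h$ and $h_i$, we may assume $h(y_1) = 0$.

Let $B = \overline{B}(y_1,\ell/10)$. By Lemma \ref{l:unique}, there is a compact set $A \subset T_{-3\ell}B$ of positive measure on which $T_t$ is single valued for all rational $t > 0$. Then $T_t$ is single valued on $A$ for all $t > 0$, because geodesics with distinct endpoints are distinct at slightly earlier times. The set $G = T_{3\ell}A$ is contained in $B$ and has positive measure. The set $S = \bigcup_{t \geq 0} T_tA$ is the zero set of the nonnegative function
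$$u(y) = \min_{x \in A} \big(d(x,y) + h(x)\big) - h(y).$$
Every point of $S \cap \{h = 0\}$ lies within $\ell/10$ of $G$, so $u(y_2) > 0$.

We have $h < -2\ell$ on $A$. So for compact intervals $J \subset [-2\ell,\infty)$ and $t \geq 0$,
$$S \cap h^{-1}(J + t) = T_t\big(S \cap h^{-1}(J)\big).$$
By Lemma \ref{l:unique}, $h_*(\nu|_S)$ is a multiple of Lebesgue measure on $(-2\ell,\infty)$. Let $\psi : \R \to [0,1]$ be smooth, supported in $(-2\ell,2\ell)$ and equal to $1$ on $[-3\ell/2,3\ell/2]$. Then $\int_S \psi'(h) \, d\nu = 0$.

Choose finite sets $A_i \subset X_i$ converging to $A$, and define $u_i$ on $X_i$ by the same formula as $u$. For $\eta > 0$, let $\zeta_i = \max\{0,\min\{1,1 - u_i/\eta\}\}$, with limit $\zeta$ on $Y$. Then $f_i = \zeta_i \, \psi(h_i)$ is a test sequence. The function $u_i + h_i$ is $1$-Lipschitz and $\partial h_i = 1$ on $U_i$. Hence $\partial u_i \leq \epsilon_i$, and so $\partial \zeta_i \geq -\epsilon_i/\eta$ almost everywhere. The inequality $\int g \, d\nu \leq 0$ of Lemma \ref{l:ode} now gives
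$$\limsup_i \int \psi(h_i) \, |\partial \zeta_i| \, d\m_i \leq -\int \zeta \, \psi'(h) \, d\nu =: \omega(\eta),$$
and $\omega(\eta) \to -\int_S \psi'(h) \, d\nu = 0$ as $\eta \to 0$. Because $k = 1$, we have $\Lip \zeta_i \leq (1 + \epsilon_i)|\partial \zeta_i|$ a.e.\ on $U_i$. Therefore
\begin{align}
\limsup_i \int \psi(h_i) \Lip \zeta_i \, d\m_i \leq \omega(\eta). \label{eq:small}
\end{align}

Fix $s \in (0,1)$ such that $u$ has a positive minimum on $\overline{B}(y_2,2s\ell)$, and let $\eta$ be smaller than this minimum. Take sets $G_i$ approximating $G$ as in Lemma \ref{l:plan}, and apply \eqref{eq:MCP} to $G_i$ and to points of $X_i$ converging to $y_2$. For large $i$, the resulting geodesics have length at most $2\ell$, stay in $\{\psi(h_i) = 1\}$, and satisfy $\zeta_i(\gamma_s) = 0$. Also $\zeta_i(\gamma_1) \to 1$ uniformly. Integrating $\Lip \zeta_i$ along them over $[s,1]$ and using \eqref{eq:small}, we get
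$$0 < \nu(G) \leq 2\ell s^{-N} \omega(\eta).$$
Letting $\eta \to 0$ gives a contradiction. This proves Theorem \ref{t:main}(a).

\subsection{Charts satisfying $(D_{k+1})$}

We first transfer Proposition \ref{p:fibers} to $X$. Given $\Lambda \in \N$, put $\epsilon = 1/(32\Lambda)$. Call $x \in X$ {\em $(\Lambda,R)$-good} if the following hold for all $r < R$, $w \in \R^k$ and $y,y' \in B(x,2r)$.
\begin{enumerate}[label=(\roman*)]
\item If $|\phi(y) - w| \leq r$, then $|\phi - w| \leq r/2$ at some point of $B(y,2\Lambda r)$.
\item If $|\phi - w| \leq \epsilon r$ at both $y$ and $y'$, then $y$ and $y'$ are joined by a finite chain of points of $B(y,10\Lambda r) \cap \{|\phi - w| \leq \epsilon r\}$ with steps of length at most $r/4$.
\end{enumerate}
The set of $(\Lambda,R)$-good points is closed.

Every generic point is $(\Lambda,R)$-good for some $R$, with $\Lambda$ as in Proposition \ref{p:fibers}. Otherwise, blow up along scales $r_i \to 0$ at which (i) or (ii) fails, and denote the limits of the data again by $y,y',w$. In case (i), approximate a point of $P_w(y)$ in $X_i$. In case (ii), apply $P_w$ to a geodesic from $y$ to $y'$. This gives a compact connected subset of $\pi^{-1}(w) \cap \overline{B}(y,9\Lambda)$ that comes within $1/32$ of both $y$ and $y'$. Approximate a $\frac{1}{8}$-chain of this set in $X_i$. In both cases we get a contradiction.

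Now assume that $(D_{k+1})$ holds a.e.\ on $U$. Then almost all of $U$ is covered by countably many compact sets $F \subset U$, on each of which all points are $(\Lambda,R)$-good and satisfy \eqref{eq:D} with $q = k+1$, for fixed $\Lambda,b,R$. Fix such a set $F$ and a density point $x \in F$. Implicit constants below may depend on $F$, but not on the scale. Let
$$\Phi = (\phi,d_x) : X \to \R^{k+1}, \qquad d_x = d(x,\cdot).$$

We claim that
\begin{align}
\cL^{k+1}(\Phi(F)) = 0. \label{eq:sard}
\end{align}
By \eqref{eq:D} and compactness, $\m(B(y,s)) \gtrsim s^{k+1}$ for $y \in F$ and $s \leq R$. The $5r$-covering lemma then shows that $\m$-null subsets of $F$ are $\cH^{k+1}$-null, so their images are null. If $d_x$ is differentiable at $y \in F$ and $\eta > 0$, then for small $s$ the set $\Phi(B(y,5s))$ lies within $\eta s$ of a hyperplane. So it has measure $\lesssim \eta s^{k+1} \lesssim \eta \, \m(B(y,s))$. Applying the covering lemma again and letting $\eta \to 0$ proves \eqref{eq:sard}.

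For $w \in \R^k$, consider the enlarged fiber
$$\Sigma_w = \{y \in X : |\phi(y) - w| \leq \dist(y,F)\},$$
which is a closed set. Whenever $|\phi(y) - w| < R$, we have
\begin{align}
\dist(y,\Sigma_w) \leq 4\Lambda|\phi(y) - w|. \label{eq:error}
\end{align}
Indeed, if $y \notin \Sigma_w$, then $r = |\phi(y) - w|$ exceeds $\dist(y,F)$. By (i), we can halve $|\phi - w|$ while moving at most $2\Lambda r$. Repeating this, we either reach $\Sigma_w$ or converge to a point of $\phi^{-1}(w) \subset \Sigma_w$.

Suppose that \eqref{eq:goal} fails at $x$. Then there are arbitrarily small $r_0 > 0$ and points $x'$ with $d(x,x') = r_0$ and $|\phi(x') - \phi(x)| \leq \epsilon r_0/2$. Consider the box
$$Q = \{w \in \R^k : |w - \phi(x)| \leq \epsilon r_0/2\} \times [r_0/4,3r_0/4].$$
We claim that for every $(w,c) \in Q$ there is a point $p \in B(x,50\Lambda r_0)$ with
\begin{align}
|\Phi(p) - (w,c)| \leq 33\Lambda \dist(p,F). \label{eq:cover}
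\end{align}

Call a pair $y,y' \in \Sigma_w$ {\em crossing} if $d_x(y) \leq c \leq d_x(y')$. By \eqref{eq:error}, both $x$ and $x'$ lie within $r_0/8$ of $\Sigma_w$. This gives a first crossing pair, at distance at most $5r_0/4$ from each other. Given a crossing pair with $r = d(y,y')$, there are two cases.

If one of the two points, call it $p$, has $\dist(p,F) \geq \epsilon r$, we stop. Then $|\phi(p) - w| \leq \dist(p,F)$ and $|d_x(p) - c| \leq r \leq 32\Lambda \dist(p,F)$, so \eqref{eq:cover} holds.

Otherwise, both points are within $\epsilon r$ of $F$. As they belong to $\Sigma_w$, we can apply (ii). By \eqref{eq:error}, each intermediate point of the resulting chain can be moved by at most $r/8$ into $\Sigma_w$. We obtain a chain in $\Sigma_w$ from $y$ to $y'$ with steps at most $r/2$. Two consecutive points of it form a new crossing pair, contained in $B(y,11\Lambda r)$, and we repeat with this pair.

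If the process never stops, the pairs converge to a point $p \in F \cap \Sigma_w$ with $d_x(p) = c$, and then $\Phi(p) = (w,c)$. In either case, summing the geometric series of displacements gives $p \in B(x,50\Lambda r_0)$. This proves the claim.

Finally, let $r_1 = 100\Lambda r_0$. Apply the $5r$-covering lemma to the balls $B(p,\dist(p,F)/10)$ with $p \in B(x,r_1/2) \setminus F$. We get disjoint balls $B_j = B(p_j,\rho_j) \subset B(x,r_1) \setminus F$ such that the balls $5B_j$ cover $B(x,r_1/2) \setminus F$. By \eqref{eq:cover}, the set $Q \setminus \Phi(F)$ is covered by balls centered at the points $\Phi(p_j)$ with radii $\lesssim \rho_j$. Let $x_j \in F$ be a nearest point to $p_j$. Doubling and \eqref{eq:D} give
$$\m(B_j) \gtrsim \m(B(x_j,\rho_j)) \gtrsim \left(\frac{\rho_j}{r_1}\right)^{k+1} \m(B(x_j,r_1)) \gtrsim \left(\frac{\rho_j}{r_0}\right)^{k+1} \m(B(x,r_1)).$$
Using \eqref{eq:sard}, we conclude that
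$$r_0^{k+1} \lesssim \cL^{k+1}(Q) \lesssim \sum_j \rho_j^{k+1} \lesssim r_0^{k+1} \, \frac{\m(B(x,r_1) \setminus F)}{\m(B(x,r_1))}.$$
The last fraction tends to $0$ with $r_0$, because $x$ is a density point of $F$. This contradiction proves \eqref{eq:goal}, so $U$ is $k$-rectifiable.

Conversely, suppose $U$ is $k$-rectifiable. By Kirchheim's density theorem \cite{kirchheim} and Lebesgue differentiation, $\m(B(x,r))/r^k$ has a positive finite limit for a.e.\ $x \in U$. So $(D_k)$ holds a.e.\ on $U$, and hence so does $(D_{k+1})$. This proves Theorem \ref{t:main}(b). The last statement of Theorem \ref{t:main} follows because $(D_N)$ holds everywhere. \qed

\subsection{Proof of Theorem \ref{t:low}}

Under either hypothesis, $(D_3)$ holds almost everywhere. Charts of dimension $1$ are rectifiable by Theorem \ref{t:main}(a). If $k \geq 2$, then $(D_3)$ implies $(D_{k+1})$, so charts of dimension $k$ are rectifiable by Theorem \ref{t:main}(b). Thus $X$ is rectifiable. A $k$-rectifiable chart has positive finite $k$-density almost everywhere. So under the density hypothesis, every chart has dimension $k = n$. \qed

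\end{document}
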